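\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Point charges and large solutions of Vlasov--Poisson]{Stability of point charges and scattering of large solutions for the repulsive Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a three dimensional collisionless gas coupled to $N\ge0$ repelling point charges. Every solution of the repulsive $N$-body problem is shown to be asymptotically stable under the addition of a small gas: density and field decay at the optimal rates, and the gas scatters with a logarithmic correction. No regularity is assumed, and the power of the weight imposed on the data is optimal.

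We then remove the smallness assumption. For large, compactly supported data the gas has a local modified scattering limit, which carries exactly the absolutely continuous part of the distribution of asymptotic velocities. For axisymmetric data of any size no mass is lost, and modified scattering holds in $L^1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We are interested in the large time behavior of a gas with distribution $f(t,x,v)\ge0$ on $\R^3\times\R^3$, in the presence of $N\geq 0$ point charges with positions $\xi_j(t)$, charges $q_j>0$ and masses $m_j>0$. With $K(x)=x/|x|^3$, the equations are
\begin{equation}\label{VP}
\begin{gathered}
(\partial_t+v\cdot\nabla_x)f+\Big(\sigma E+\sum_jq_jK(x-\xi_j)\Big)\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad \rho=\int f\,dv,\\
m_j\ddot\xi_j=q_jE(t,\xi_j)+\sum_{k\ne j}q_jq_kK(\xi_j-\xi_k).
\end{gathered}
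\end{equation}
The constant $\sigma\in\R$ is positive if the gas repels itself. The case $N=1$, $f=\mu^2$ is the system studied by Pausader, Widmayer and Yang \cite{PWY}.

We prescribe data at time $t=1$: a Borel function $f_1\ge0$, distinct positions $\xi_j(1)$ and arbitrary velocities $\dot\xi_j(1)$. The initial phase space and our weight on it are
\[
\PP=\{(x,v):x\neq\xi_j(1)\text{ for all }j\},\qquad w(x,v)=1+|x|+|v|+\sum_j|x-\xi_j(1)|^{-1/2}.
\]
A \emph{solution} is a pair $(f,\xi)$ such that $\rho\in L^\infty_{loc,t}(L^1_x\cap L^\infty_x)$, $E$ is continuous, the $\xi_j$ are distinct $C^2$ solutions of their equations, and $f$ is the image of $f_1$ under the characteristic flow $(X(t),V(t))$. This flow is well defined on $\PP$, see Section \ref{sec:flow}.

\subsection{Main results}
Both results are expressed through the asymptotic velocities $\eta_j=\lim\xi_j(t)/t$ and $v_\infty=\lim X(t)/t$. Let $\nu$ be the image of the measure $f_1\,dxdv$ under $v_\infty$, and set
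\begin{equation}\label{profile}
\begin{gathered}
\E_\infty=K*\nu,\qquad \F_\infty(v)=\sigma\E_\infty(v)+\sum_jq_jK(v-\eta_j),\\
g(t,x,v)=f\big(t,x+tv-\F_\infty(v)\log t,\,v\big).
\end{gathered}
\end{equation}
We say that a characteristic \emph{scatters} if, for some $x_\infty\in\R^3$,
\begin{equation}\label{scatter}
X(t)=x_\infty+tv_\infty-(1+\log t)\F_\infty(v_\infty)+o(1),\qquad V(t)=v_\infty-t^{-1}\big(\F_\infty(v_\infty)+o(1)\big).
\end{equation}

\begin{theorem}[Small gas, any number of charges]\label{thm:small}
Fix $N\ge0$, $\sigma\in\R$, $n>3$, $A>0$ and any initial data for the charges. There is $\eps>0$ such that if
\begin{equation}\label{data}
0\le f_1\le\Lambda w^{-n},\qquad \|f_1\|_{L^1}\le M,\qquad M+\Lambda\le A,
\end{equation}
and $\min\{M,\Lambda\}\le\eps$, then \eqref{VP} has a global solution. Every global solution with these data has the following properties, for each $0<\theta<\theta_*:=\min\{1,\frac23(n-3)\}$.
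\begin{enumerate}
\item The density and the field decay at the optimal rates:
\[
\begin{gathered}
\rho(t,x)\lesssim\Lambda t^{-3}(1+|x|/t)^{3-n},\qquad |E(t,x)|\lesssim M^{1/3}\Lambda^{2/3}t^{-2},\\
\|t^2E(t,t\,\cdot)-\E_\infty\|_{L^\infty}\lesssim t^{-\theta}.
\end{gathered}
\]
\item The $\eta_j$ exist and are distinct, and there are $\xi_j^\infty\in\R^3$ such that
\[
\xi_j(t)=\xi_j^\infty+t\eta_j-\frac{q_j}{m_j}\Big(\E_\infty(\eta_j)+\sum_{k\ne j}q_kK(\eta_j-\eta_k)\Big)\log t+O(t^{-\theta}).
\]
\item Every characteristic scatters, with errors $O(t^{-\theta})$ in place of $o(1)$, locally uniformly on $\PP$. The function $g(t)$ converges in $L^r(\R^6)$ for $1\le r<\infty$, and uniformly if $f_1$ is continuous.
\end{enumerate}
The solution is unique if $N=1$ and $n>9$, and for any $N$ if $f_1\lesssim e^{-w^\gamma}$ for some $\gamma>1$.
\end{theorem}

We call data \emph{axisymmetric} if $f_1$ and all $(\xi_j(1),\dot\xi_j(1))$ are invariant under the rotations about one axis. The gas may swirl and may touch the axis.

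\begin{theorem}[Gas of arbitrary size]\label{thm:large}
Let $N\ge0$, $\sigma>0$, and let $(f,\xi)$ be a global solution such that $f_1$ is bounded and has compact support in $\PP$. Then the $\eta_j$ exist and are distinct, $v_\infty$ exists $f_1\,dxdv$-almost everywhere, and
\[
\iint\frac{d\nu(v)\,d\nu(v')}{|v-v'|}<\infty,\qquad \|t^2E(t,t\,\cdot)-\E_\infty\|_{L^{6/5}}\lesssim t^{-1/4}.
\]
\begin{enumerate}
\item There is $f_\infty\in L^1\cap L^\infty(\R^6)$ such that $g(t)\to f_\infty$ in $L^r_{loc}(\R^6)$ for $1\le r<\infty$. Moreover, $\int f_\infty\,dx$ is the density of the absolutely continuous part of $\nu$.
\item If $\nu$ is absolutely continuous, then $f_1\,dxdv$-almost every characteristic scatters, and $g(t)\to f_\infty$ in $L^r(\R^6)$ for $1\le r<\infty$.
\item If the data are axisymmetric, then $\nu$ is absolutely continuous, so that (2) applies.
\end{enumerate}
\end{theorem}

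\begin{remark}\label{rem}
\begin{enumerate}
\item The main theorem of \cite{PWY} (Theorem 6.1 there) treats $N=1$. It assumes smallness of weighted derivatives, and of moments which imply \eqref{data} with $n=30$ and small $M,\Lambda$. Several charges are proposed there as an open problem. Theorem \ref{thm:small} solves this problem, needs no derivative, allows either the mass or the amplitude to be large, and improves the rate $t^{-1/10}$ of \cite{PWY} to $t^{-\theta}$ for every $\theta<1$, as soon as $n\ge9/2$. For $n>6$, the bound on $\rho$ also gives $|E|\lesssim(t+|x|)^{-2}$.
\item The range $n>3$ is optimal. If $x_0\neq\xi_j(1)$ and $c>0$ is small, let $f_1=\eps(1+|v|)^{-3}$ on $\{|x-x_0|\le c,\ |v|\le|x-x_0|^{-1}\}$ and $f_1=0$ elsewhere. Then $f_1\lesssim\eps w^{-3}$ and $\|f_1\|_{L^1}\lesssim\eps$, but $\rho(1)$ is unbounded.
\item For the data of Theorem \ref{thm:large}, a global solution exists by \cite{LP,Pf} when $N=0$. When $N\geq1$ it exists by \cite{MMP}, where the constants and the mass of the gas are normalized to one. Our proofs do not use these results.
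\end{enumerate}
\end{remark}

\subsubsection{Prior work}
Without charges, decay of small solutions goes back to \cite{BD}, and modified scattering is proved in \cite{CK,IPWW,FOPW,Big}. For large data it is known under spherical symmetry \cite{Ho,Pan1}, for small perturbations of spherically symmetric solutions \cite{Big}, and under an a priori assumption on the decay of the field \cite{Pan2}. For general large data one has the decay estimates of Illner--Rein and Perthame \cite{IR,Per}, and Wang \cite{W2} recently proved that velocities stay bounded. To our knowledge, Theorem \ref{thm:large} is new even for $N=0$.

With repulsive charges, the Cauchy problem and the propagation of moments are studied in \cite{CM,MMP,DMS,W1}. The asymptotic results that we know of concern one charge and a small gas: the radial case \cite{PW}, the general case \cite{PWY}, and the attractive problem \cite{KW}. For the repulsive $N$-body problem without gas, see \cite{Rein}.

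\subsection{The method}
The proof in \cite{PWY} integrates the Kepler problem, which is no longer possible with several charges. We work instead in pseudo-conformal variables, as in \cite{FOPW}, and use inequalities along single characteristics.

\subsubsection{Small gas}
The energy of a particle in the frame of a charge, and the convexity of its distance to that charge, were used for the Cauchy problem in \cite{CM,MMP}. We combine pseudo-conformal versions of the two, and obtain a bound on $tV-X$ that is \emph{linear} in $w$, however often the particle is deflected. This is the source of the range $n>3$. As in \cite{IPWW,PWY}, the field converges because it only sees a slowly varying average of $f$. Uniqueness uses the second order nature of the characteristic equations, as in \cite{Mi}.

\subsubsection{Large gas}
The identity of \cite{IR,Per} makes the rescaled field converge in $L^{6/5}$. By Liouville's theorem, this is enough to follow almost every characteristic for as long as $|tV-X|$ is below a small power of $t$. Obtaining a weak form of scattering from such an identity is in the spirit of \cite{TY}, and we use maximal functions along trajectories as in \cite{CDL}. It then remains to show that $\log|tV-X|=o(\log t)$ in measure. Under axial symmetry, angular momentum removes one direction from $tV-X$, and the finite Coulomb energy of $\nu$ is exactly strong enough to conclude.

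\subsection{Further remarks and perspectives}
One would like the conclusions of Theorem \ref{thm:small} for all large data when $\sigma>0$, and we do not prove this. Theorem \ref{thm:large} reduces its $L^1$ version to the absence of a singular part in $\nu$, which remains open without symmetry. It gives no pointwise decay, even for axisymmetric data. In Theorem \ref{thm:small}, uniqueness is proved only in the two classes indicated. The bounds on derivatives and the rate of uniform convergence of $g$ in \cite{PWY} depend on regularity of the data, and we do not discuss them.

\subsection{Organization of the paper}
Section \ref{sec:flow} studies the flow in a given bounded field, and Section \ref{sec:field} the field that this flow generates. Existence and uniqueness are shown in Section \ref{sec:nonlinear}, and Theorem \ref{thm:small} is completed in Section \ref{sec:asymp}. Section \ref{sec:large} proves Theorem \ref{thm:large}.

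\medskip\noindent\textbf{Notation.} Implicit constants may depend on $\sigma,q_j,m_j,n,A,\theta$ and the initial data of the charges. We write $z=(x,v)\in\PP$, $d\mu=f_1dz$, and
\[
\ell(t)=1+\log t,\qquad\omega(r)=r\big(1+\log_+(1/r)\big).
\]
We use three standard bounds, valid for $0\le\theta<1$ and $h\ge0$:
\begin{gather}
|K(a)-K(b)|\lesssim\sum_{c\in\{a,b\}}\min\{|c|^{-2},|a-b||c|^{-3}\}\lesssim|a-b|^\theta\big(|a|^{-2-\theta}+|b|^{-2-\theta}\big),\label{K1}\\
\big\||\cdot|^{-2-\theta}*h\big\|_{L^\infty}\lesssim\|h\|_{L^1}^{(1-\theta)/3}\|h\|_{L^\infty}^{(2+\theta)/3},\label{K2}\\
|K*h(a)-K*h(b)|\lesssim(\|h\|_{L^1}+\|h\|_{L^\infty})\,\omega(|a-b|).\label{K3}
\end{gather}

\subsection{Reduction to pseudo-conformal variables}
Let
\[
y=x/t,\qquad p=tv-x,\qquad Y_j=\xi_j/t,\qquad P_j=t\dot\xi_j-\xi_j.
\]
The map $(x,v)\mapsto(y,p)$ preserves Lebesgue measure, and $v=y+p/t$. The rescaled density and field are $\varrho(t,y)=t^3\rho(t,ty)=\int f\,dp$ and $\E(t,y)=t^2E(t,ty)=K*\varrho$. The charges and the characteristics solve the following system with $\G=\E$:
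\begin{equation}\label{ODE}
\begin{aligned}
\dot Y_j&=t^{-2}P_j,& m_j\dot P_j&=t^{-1}q_j\Big(\G(t,Y_j)+\sum_{k\ne j}q_kK(Y_j-Y_k)\Big),\\
\dot y&=t^{-2}p,&\dot p&=t^{-1}\F(t,y),\qquad \F=\sigma\G+\sum_jq_jK(y-Y_j).
\end{aligned}
\end{equation}

\section{Analysis of the flow in a given field}\label{sec:flow}

Let $I=[1,T]$ or $[1,\infty)$. In this section $\G$ is any continuous field on $I\times\R^3$ with $|\G|\le B$, which has modulus of continuity $C\omega$ in $y$, locally uniformly in $t$. By Osgood's theorem, \eqref{ODE} is uniquely solvable until a collision occurs. Constants may depend on $B$, but not on $T$ or on the modulus. On a bounded interval, the field of any solution is of this type.

\begin{lemma}\label{lem:charges}
There is $d\gtrsim1$ such that, on $I$,
\[
|Y_j-Y_k|\ge4d\quad(j\ne k),\qquad|\dot P_j|\lesssim t^{-1},\qquad|P_j|\lesssim\ell,\qquad|Y_j|\lesssim1.
\]
\end{lemma}
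\begin{proof}
We compute
\[
\frac d{dt}\Big(\sum_j\frac{m_j|P_j|^2}{2t}+\sum_{j<k}\frac{q_jq_k}{|Y_j-Y_k|}\Big)=t^{-2}\sum_j\Big(q_jP_j\cdot\G(t,Y_j)-\frac{m_j}2|P_j|^2\Big)\le Ct^{-2}.
\]
This gives the first bound, and the others follow from \eqref{ODE}.
\end{proof}

For $R\ge1$, set $T_R=R^{3/2}$ and $\ell_R(t)=1+\log_+(t/T_R)$.

\begin{proposition}\label{prop:flow}
For $t\in I$, the flow of \eqref{ODE} is a measure preserving homeomorphism from $\PP$ onto $\{(y,p):y\ne Y_j(t)\text{ for all }j\}$. If $w(z)\le R$, then
\begin{equation}\label{flow}
|p(t)|\lesssim R\,\ell_R(t),\qquad|y(t)|\lesssim R,\qquad|y(t)-Y_j(t)|\gtrsim\min\{tR^{-2},R^{-1/2}\}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1}: energy. Let $0\le\chi\le1$ be smooth, equal to $1$ on $B(0,d)$ and supported in $B(0,2d)$. Put $Z_j=y-Y_j$ and
\[
u=\sum_j\chi(Z_j)P_j,\qquad\tilde p=p-u,\qquad\Phi=\sum_j\frac{q_j}{|Z_j|},\qquad H=\tfrac12|\tilde p|^2+t\Phi .
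\]
From \eqref{ODE},
\[
\dot H=\Phi+\tilde p\cdot(t^{-1}\sigma\G-\dot u)-t^{-1}\sum_jq_jK(Z_j)\cdot(u-P_j).
\]
The last sum is $O(\ell)$, since $u=P_j$ when $|Z_j|\le d$. Lemma \ref{lem:charges} gives $|\dot u|\lesssim t^{-1}+t^{-2}\ell|\tilde p|$, and hence
\begin{equation}\label{dH}
|\dot H-\Phi|\lesssim t^{-1}(\ell+|\tilde p|)+t^{-2}\ell|\tilde p|^2 .
\end{equation}
In particular $|\dot H|\lesssim1+H$, which excludes collisions in both directions of time. As the vector field is divergence free, the first assertion follows.

\textbf{Step 2}: convexity. Let $S=\sum_j\chi(Z_j)\frac{Z_j}{|Z_j|}\cdot(p-P_j)$, so that $|S|\lesssim|\tilde p|+\ell$. When we differentiate $S$, the derivative of $Z_j/|Z_j|$ contributes a nonnegative term, and that of $\chi(Z_j)$ contributes $O(t^{-2}(|\tilde p|+\ell)^2)$. On the support of $\chi(Z_j)$ we have $\dot p-\dot P_j=t^{-1}q_jK(Z_j)+O(t^{-1})$. Since $\Phi^2\lesssim1+\sum_j\chi(Z_j)|Z_j|^{-2}$, there is $c>0$ with
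\begin{equation}\label{mor}
c\,\Phi^2\le t\dot S+C(1+t^{-1}|\tilde p|^2).
\end{equation}

\textbf{Step 3}: times $t\le T_R$. Let $J=I\cap[1,T_R]$ and $L^2=R^2+\max_JH$. On $J$ we have $\ell\lesssim R^{1/2}$ and $|\tilde p|+|S|\lesssim L$. We integrate \eqref{mor}, treating $t\dot S$ by parts, and then use Cauchy--Schwarz:
\[
\int_J\Phi^2\,dt\lesssim T_RL+L^2\log T_R\lesssim R^{1/2}L^2,\qquad\int_J\Phi\,dt\lesssim T_R^{1/2}R^{1/4}L=RL .
\]
Since $H(1)\lesssim R^2$ and $t^{-2}\ell$ is integrable, \eqref{dH} and Gr\"onwall's lemma give $L^2\lesssim R^2+RL$. Thus $H\lesssim R^2$ on $J$, so that $|p|\lesssim R$ and $\Phi\lesssim R^2/t$ there.

\textbf{Step 4}: times $t\ge T_R$. By \eqref{dH} and Young's inequality,
\[
\frac d{dt}\frac Ht=\frac{\dot H-\Phi}t-\frac{|\tilde p|^2}{2t^2}\le Ct^{-2}\ell\Big(1+\frac Ht\Big).
\]
Hence $\Phi\le H/t\lesssim R^2/T_R=R^{1/2}$. It follows that $|\F(t,y(t))|\lesssim R$, and so $|p|\lesssim R\ell_R$. Integrating $\dot y$ bounds $y$.
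\end{proof}

\section{Bounds on the electric field}\label{sec:field}

Keep $\G$ as in Section \ref{sec:flow} and assume \eqref{data}. Let $\varrho(t)$ be the image of $\mu$ under $y(t)$, and let $\E=K*\varrho$. For $R\in\{1,2,4,\dots\}$, let $\mu_R$ be the restriction of $\mu$ to $\{R/2<w\le R\}$, and let $\varrho_R(t)$ be its image. By \eqref{flow}, preservation of measure and \eqref{K3},
\begin{equation}\label{crude}
\|\varrho_R(t)\|_{L^\infty}\lesssim\Lambda R^{3-n}\ell^3,\qquad\|\varrho(t)\|_{L^\infty}\lesssim\Lambda\ell^3,\qquad|\E(t,y)-\E(t,y')|\lesssim\ell^3\omega(|y-y'|).
\end{equation}

\begin{proposition}\label{prop:field}
Let $\eps_\theta=M^{(1-\theta)/3}\Lambda^{(2+\theta)/3}$. For $0<\theta<\theta_*$ and $t\le t'$ in $I$,
\begin{equation}\label{cauchy}
\|\E(t')-\E(t)\|_{L^\infty}\lesssim\eps_\theta\,\ell(t)^4t^{-\theta}\min\{1,(t'-t)/t\}^\theta,\qquad\|\E(t)\|_{L^\infty}\lesssim\eps_0+\eps_\theta .
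\end{equation}
\end{proposition}
\begin{proof}
First let $t'\le2t$. If $w\le R$, then $|y(t')-y(t)|\lesssim R\ell t^{-2}(t'-t)$. Using \eqref{K1}, \eqref{K2} and \eqref{crude},
\begin{align*}
|\E(t',a)-\E(t,a)|&\le\sum_R\int|K(a-y(t'))-K(a-y(t))|\,d\mu_R\\
&\lesssim\sum_RM^{\frac{1-\theta}3}\big(\Lambda R^{3-n}\ell^3\big)^{\frac{2+\theta}3}\big(R\ell t^{-2}(t'-t)\big)^\theta .
\end{align*}
The sum converges because $\theta<\frac23(n-3)$. For $t'>2t$ we sum over dyadic time intervals. The second bound follows from the first, since $\|\E(1)\|_{L^\infty}\lesssim\eps_0$ by \eqref{K2}.
\end{proof}

When the field is self-consistent, the logarithm in \eqref{crude} can be removed.

\begin{proposition}\label{prop:density}
If $\G=\E$, then $\varrho(t,y)\lesssim\Lambda(1+|y|)^{3-n}$.
\end{proposition}
\begin{proof}
We claim that, for $w(z)\le R$,
\begin{equation}\label{center}
\big|p(t)-\F(t,y(t))\log_+(t/T_R)\big|\lesssim R .
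\end{equation}
For $t\le T_R$ this is part of \eqref{flow}. For $T_R\le\tau\le t$, Lemma \ref{lem:charges} and \eqref{flow} give
\[
|y(\tau)-y(t)|+|Y_j(\tau)-Y_j(t)|\lesssim R\,\ell_R(\tau)/\tau ,
\]
and $|y-Y_j|\gtrsim R^{-1/2}$ at both times. By \eqref{K1}, \eqref{crude} and \eqref{cauchy},
\[
|\F(\tau,y(\tau))-\F(t,y(t))|\lesssim R^{5/2}\ell_R(\tau)\tau^{-1}+R\,\ell(\tau)^5\tau^{-\theta}.
\]
The integral of the right side against $d\tau/\tau$ over $[T_R,\infty)$ is $O(R)$, which proves \eqref{center}.

Therefore the particles of $\mu_R$ located at a given $y$ at time $t$ have their momenta in one ball of radius $O(R)$. Hence $\varrho_R\lesssim\Lambda R^{3-n}$. Since $\varrho_R$ vanishes unless $|y|\lesssim R$, we conclude by summing over $R$.
\end{proof}

\section{Nonlinear analysis: existence and uniqueness}\label{sec:nonlinear}

\subsection{Existence and bootstrap}\label{ssec:exist}
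Take $B=1$ and $\theta=\theta_*/2$. By \eqref{cauchy}, we can choose $\eps$ so that
\begin{equation}\label{half}
\|\G\|_{L^\infty(I\times\R^3)}\le1\quad\Longrightarrow\quad\|\E\|_{L^\infty(I\times\R^3)}\le\tfrac12 .
\end{equation}
We also arrange that $\|\E(1)\|_{L^\infty}\le\frac12$. Let $\mathcal C$ be the set of fields on $[1,\infty)\times\R^3$ such that
\[
|\G|\le1,\qquad|\G(t,y)-\G(t,y')|\le C_1\ell(t)^3\omega(|y-y'|),\qquad|\G(t,y)-\G(t',y)|\le C_1|t-t'|^\theta .
\]
It is convex, and compact for locally uniform convergence. If $C_1$ is large, then \eqref{crude}, \eqref{cauchy} and \eqref{half} show that $\G\mapsto\E$ maps $\mathcal C$ into itself.

This map is continuous. Indeed, if $\G_k\to\G$ in $\mathcal C$, then the charges and each characteristic converge, by the bounds of Section \ref{sec:flow} and uniqueness for \eqref{ODE}. Thus $\varrho_k(t)\to\varrho(t)$ against bounded continuous functions. The uniform bounds in $L^1\cap L^\infty$ then give $\E_k\to\E$ pointwise, hence in $\mathcal C$. The Schauder--Tychonoff theorem provides a fixed point, which is a global solution.

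Now consider any global solution with the same data. Proposition \ref{prop:field}, applied on bounded intervals with the corresponding value of $B$, shows that $t\mapsto\|\E(t)\|_{L^\infty}$ is continuous. By \eqref{half} and a continuity argument, $\|\E(t)\|_{L^\infty}\le\frac12$ for all $t$. So Sections \ref{sec:flow} and \ref{sec:field} apply to this solution with $B=1$ and $I=[1,\infty)$.

\subsection{Uniqueness}
No smallness is needed here.

\begin{proposition}\label{prop:unique}
Assume that $N=1$ and $f_1\lesssim w^{-n}$ with $n>9$, or that $f_1\lesssim e^{-w^\gamma}$ with $\gamma>1$. Then there is at most one solution on $[1,T]$.
\end{proposition}

\begin{proof}
Take two solutions, labeled $i=1,2$, and denote their differences by $\delta X$, $\delta V$, $\delta\xi$. We use the original variables. Constants may depend on $T$ and on the solutions, but not on the large parameters $\kappa,\lambda$. Let
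\[
D(t)=\|E^1(t)-E^2(t)\|_{L^\infty},\qquad\zeta(t)=e^{-\lambda^2+\kappa\lambda(t-1)}.
\]
The function $D$ is continuous and $D(1)=0$. We will show that
\begin{equation}\label{boot}
D\le\kappa\lambda^2\zeta\ \text{ on }[1,t]\quad\Longrightarrow\quad D(t)\le C_3\lambda^2\zeta(t).
\end{equation}
Fixing $\kappa>C_3$, we get $D\le\kappa\lambda^2\zeta$ on $[1,T]$. Then $\lambda\to\infty$ gives $D=0$, which proves the proposition.

\textbf{Step 1}: differences of trajectories. Assume the left side of \eqref{boot}. By \eqref{K3},
\[
|E^1(x)-E^2(x')|\lesssim\lambda^2(|x-x'|+\kappa\zeta).
\]
Thus $U=|\delta\xi|+\lambda^{-1}|\delta\dot\xi|$ satisfies $\dot U\lesssim\lambda U+\kappa\lambda\zeta$. For large $\kappa$ this gives $|\delta\xi|\lesssim\zeta$.

Now fix $z$ with $w(z)\le R$, and put
\[
r_i=\min_j|X^i-\xi^i_j|,\qquad b_i=\max\{\lambda,r_i^{-3/2}\},\qquad b=\max\{b_1,b_2\}.
\]
By \eqref{K1}, $|\delta\dot V|\lesssim b^2(|\delta X|+\zeta)+\kappa\lambda^2\zeta$. Hence $W=|\delta X|+\zeta+b^{-1}|\delta V|$ satisfies
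\[
\dot W\le\big(C_2b+(\dot b/b)_-\big)W+C\kappa\lambda\zeta
\]
almost everywhere, where $(\cdot)_-\ge0$ is the negative part. For $\kappa\ge2C_2$, Gr\"onwall's lemma yields
\begin{equation}\label{amp}
|\delta X(t)|\lesssim\zeta(t)\prod_{i=1,2}\exp\int_1^T\big(C_2(b_i-\lambda)+(\dot b_i/b_i)_-\big)\,d\tau .
\end{equation}

\textbf{Step 2}: close encounters. By \eqref{flow}, $|X^i|+|V^i|\lesssim R$ and $r_i\gtrsim R^{-2}$. Choose $r_0\in(0,1)$ so small that, whenever $r_i<r_0$, only one charge is within distance $2r_0$ and $\ddot r_i\ge c\,r_i^{-2}$. Take $\lambda^{-2/3}<r_0/2$. Call \emph{passage} a component of $\{\tau:r_i(\tau)<r_0\}$ on which $r_i$ goes below $\lambda^{-2/3}$. The integrand in \eqref{amp} vanishes outside the passages.

On a passage, $r_i$ is convex. If $r_*$ is its minimum, then $\dot r_i^2\ge2c(1/r_*-1/r_i)$. Therefore, over one passage,
\[
\int r_i^{-3/2}d\tau\lesssim\int_{r_*}^\infty\frac{r^{-3/2}\,dr}{(1/r_*-1/r)^{1/2}}=\pi,\qquad\int(\dot b_i/b_i)_-\,d\tau\le\log r_*^{-3/2}\le3\log R+C.
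\]
A passage other than the whole interval $[1,T]$ lasts at least $c/R$, so there are $O(R)$ of them.

If $N=1$ and $\lambda$ is large, there is at most one. To see this, let $Z=X^i-\xi_1^i$, so that $\ddot Z=q_1K(Z)+O(1)$. Then $a=(|\dot Z|^2+2q_1/|Z|)^{1/2}$ satisfies $|\dot a|\lesssim1$. If a passage occurs, then throughout $[1,T]$ the function $a$ is comparable to a constant $a_0\gtrsim\lambda^{1/3}$, and $|Z|\lesssim a_0$. Hence $\frac{d^2}{d\tau^2}|Z|^2\ge a^2-Ca_0>0$, and $\{r_i<r_0\}$ is an interval.

In conclusion $|\delta X|\lesssim\Gamma_R\zeta$, where $\Gamma_R=R^6$ if $N=1$, and $\Gamma_R=e^{CR\log(2R)}$ in general.

\textbf{Step 3}: difference of fields. Let $\Lambda_R$ be the supremum of $f_1$ on $\{R/2<w\le R\}$. The image of $\mu_R$ under $X^i(t)$ has density $O(\Lambda_RR^3)$ and lies in a ball of radius $CR$. By the first bound in \eqref{K1} and rearrangement, and since $\Gamma_R\zeta\ge e^{-\lambda^2}$,
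\[
D(t)\lesssim\sum_R\Lambda_RR^3\int_{|x|\le CR}\min\{|x|^{-2},\Gamma_R\zeta|x|^{-3}\}\,dx\lesssim\lambda^2\zeta\sum_R\Lambda_RR^3\Gamma_R\log(2R).
\]
The last sum converges under either hypothesis. This proves \eqref{boot}.
\end{proof}

\section{Asymptotic behavior of small solutions}\label{sec:asymp}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Existence and uniqueness were shown in Section \ref{sec:nonlinear}. Consider any global solution. Since $\theta<\theta_*$ is arbitrary, we may absorb logarithms into $t^{-\theta}$.

\textbf{Step 1}: field and trajectories. The first two bounds in (1) follow from Proposition \ref{prop:density} and \eqref{K2}. By Lemma \ref{lem:charges} and \eqref{flow}, the limits $\eta_j$ and $v_\infty$ exist, and for $w\le R$,
\[
\begin{gathered}
|Y_j-\eta_j|\lesssim\ell/t,\qquad|y-v_\infty|+|V-v_\infty|\lesssim R\ell/t,\\
|\eta_j-\eta_k|\ge4d,\qquad|v_\infty-\eta_j|\gtrsim R^{-1/2}.
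\end{gathered}
\]
Thus $\varrho(t)\rightharpoonup\nu$, and $\nu$ has a bounded density. So the uniform limit of $\E(t)$ given by \eqref{cauchy} is $\E_\infty$, which completes (1).

It follows that $\F(t,y(t))=\F_\infty(v_\infty)+O_R(t^{-\theta})$, and hence
\begin{equation}\label{pasym}
p(t)=\F_\infty(v_\infty)\log t-x_\infty+O_R(t^{-\theta})
\end{equation}
for some $x_\infty$. Integrating $\dot y=t^{-2}p$ from infinity gives \eqref{scatter}. The same argument for $(Y_j,P_j)$ gives (2).

\textbf{Step 2}: the limiting map. Define
\begin{equation}\label{Omega}
\Omega_t(z)=\big(X-tV+\F_\infty(V)\log t,\ V\big),\qquad\Omega(z)=(x_\infty,v_\infty),
\end{equation}
so that $g(t)=f_1\circ\Omega_t^{-1}$. The map $\Omega_t$ is a measure preserving homeomorphism between open sets of full measure. Its domain $\{V(t)\neq\eta_j\text{ for all }j\}$ contains any given compact subset of $\PP$ for large $t$. By \eqref{pasym} and \eqref{K3}, $\Omega_t\to\Omega$ locally uniformly on $\PP$.

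We claim that $\Omega$ is injective. If $\Omega(z)=\Omega(z')$, then $U(t)=\sup_{\tau\ge t}|p(\tau)-p'(\tau)|$ tends to $0$, and $|y-y'|\le U/t$. For large $t$ both trajectories stay away from the $Y_j$. Since $\omega(U/t)\le t^{-1}\ell\,\omega(U)$, we get
\[
U(t)\lesssim\int_t^\infty\tau^{-2}\ell(\tau)\,\omega(U(\tau))\,d\tau .
\]
Osgood's lemma gives $U=0$ for large $t$, so $z=z'$. By invariance of domain, $\Omega$ is a homeomorphism onto an open set.

\textbf{Step 3}: convergence of $g$. Suppose $t_k\to\infty$ and $c_k\to\Omega(z)$. Then $\Omega_{t_k}^{-1}(c_k)\to z$. Indeed, let $O$ be a small open ball about $z$. For large $k$, a fixed ball about $\Omega(z)$ avoids $\Omega_{t_k}(\partial O)$ and contains $\Omega_{t_k}(z)$. By connectedness it lies in $\Omega_{t_k}(O)$.

Let $h\in C_c(\PP)$, and extend $h\circ\Omega_t^{-1}$ and $h\circ\Omega^{-1}$ by zero. We claim that the first converges uniformly to the second. Take any points $c_k$ and times $t_k\to\infty$ at which one of the two functions is nonzero. Along a subsequence, $c_k\to\Omega(z)$ for some $z\in\operatorname{supp}h$. By the previous paragraph both values then tend to $h(z)$, which proves the claim.

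The supports stay bounded, so the convergence also holds in $L^r$, and $\Omega$ preserves measure. Finally, $C_c(\PP)$ is dense in $L^r$ for $r<\infty$, and a continuous $f_1\le\Lambda w^{-n}$ is a uniform limit of functions in $C_c(\PP)$. This gives (3), with limit $f_1\circ\Omega^{-1}$.
\end{proof}

\section{Asymptotic behavior of large solutions}\label{sec:large}

We now prove Theorem \ref{thm:large}. Here $\G=\E$, and constants may depend on the solution. By Proposition \ref{prop:flow}, on each bounded time interval the gas stays in a compact set and away from the charges.

\subsection{The pseudo-conformal identity}
Let
\[
\mathcal K=\int|p|^2d\mu+\sum_jm_j|P_j|^2,\qquad
\mathcal U=\frac\sigma2\iint\frac{\varrho(y)\varrho(y')}{|y-y'|}+\sum_j\int\frac{q_j\varrho(y)}{|y-Y_j|}+\sum_{j<k}\frac{q_jq_k}{|Y_j-Y_k|}.
\]
From \eqref{ODE} we get $\dot{\mathcal K}=-2t\,\dot{\mathcal U}$. (For the first term of $\mathcal U$, smooth the kernel and use that $\varrho$ is bounded.) Thus, as in \cite{IR,Per},
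\begin{equation}\label{pc}
\frac d{dt}\Big(\frac{\mathcal K}{2t}+\mathcal U\Big)=-\frac{\mathcal K}{2t^2},\qquad\text{so that}\qquad\mathcal K\lesssim t,\quad\mathcal U\lesssim1,\quad\int_1^\infty\frac{\mathcal K}{t^2}\,dt<\infty .
\end{equation}
It follows that the $\eta_j$ exist and are distinct, with $|Y_j-\eta_j|\lesssim t^{-1/2}$. By Cauchy--Schwarz, for $\mu$-almost every $z$ the limit $v_\infty$ exists and
\begin{equation}\label{displ}
|y(t)-v_\infty|^2\le\frac1t\int_t^\infty\frac{|p|^2}{\tau^2}\,d\tau=o(t^{-1}),\qquad\int|y(t)-v_\infty|^2d\mu\lesssim t^{-1}.
\end{equation}
By Fatou's lemma, $\nu$ has finite Coulomb energy. By scaling, $\|K(\cdot-a)-K\|_{L^{6/5}}=C|a|^{1/2}$. Minkowski's inequality then gives
\begin{equation}\label{L65}
\|\E(t)-\E_\infty\|_{L^{6/5}}+\|\F(t)-\F_\infty\|_{L^{6/5}}\lesssim t^{-1/4},\qquad\|\F_\infty(\cdot-a)-\F_\infty\|_{L^{6/5}}\lesssim|a|^{1/2}.
\end{equation}
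This proves the first assertions of the theorem. The usual interpolation with $\|f\|_{L^\infty}$ also gives $\|\varrho\|_{L^{5/3}}\lesssim\mathcal K^{3/5}$, and so $\|\nabla\E\|_{L^{5/3}}\lesssim t^{3/5}$.

\subsection{Scattering trajectories}
Let $\F^\flat(t,y)=\int\F_\infty(y-t^{-1/4}a)\varphi(a)\,da$, where $\varphi$ is a standard mollifier. This field is bounded in $L^1_{loc}$, uniformly in $t$. The field $t\partial_t\F^\flat$ has the same form, with a function of mean zero in place of $\varphi$. By \eqref{L65} and the definition of $\F_\infty$,
\begin{equation}\label{flat}
\|\F^\flat-\F_\infty\|_{L^{6/5}}+\|t\partial_t\F^\flat\|_{L^{6/5}}\lesssim t^{-1/8},\qquad\|\nabla\F^\flat\|_{L^\infty}\lesssim t^{3/4}.
\end{equation}
Fix $\beta=1/40$, and define the bulk region $\B_t=\{(y,p):|y|\le t^\beta,\ |p|\le t^\beta\}$. With $\mathsf M$ the Hardy--Littlewood maximal operator, set
\[
e(t,y)=t^{-1}|\F-\F^\flat|+\ell\big(|\partial_t\F^\flat|+t^{\beta-2}\|\nabla\F^\flat\|_{L^\infty}\big)+t^{-2}\mathsf M(\nabla\E).
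\]
H\"older's inequality gives
\[
\int_{\B_t}e\,dydp\lesssim\ell\,t^{\frac72\beta-\frac98}+\ell\,t^{7\beta-\frac54}+t^{\frac{21}5\beta-\frac75}\lesssim t^{-1-\beta}.
\]
We now consider all characteristics, whether or not they carry mass. Since the flow preserves Lebesgue measure,
\begin{equation}\label{IT}
I_T(z):=\int_T^\infty\mathbf 1_{\B_t}(y(t),p(t))\,e(t,y(t))\,dt\qquad\text{satisfies}\qquad\int_\PP I_T\,dz\lesssim T^{-\beta}.
\end{equation}
Let $\hat p(t)=p(t)-\F^\flat(t,y(t))\log t$. As long as $(y,p)\in\B_t$, we have
\begin{equation}\label{dphat}
\Big|\frac{d\hat p}{dt}\Big|\le e(t,y(t)),\qquad\ell(t)\Big|\frac d{dt}\F^\flat(t,y(t))\Big|\le e(t,y(t)).
\end{equation}

Let $\Sc$ be the set of $z\in\PP$ such that $I_1(z)<\infty$ and $(y(t),p(t))\in\B_t$ for all large $t$. The maps $\hat\Omega_t=(-\hat p(t),y(t))$ preserve measure. By \eqref{dphat} they converge on $\Sc$ to a limit $\Omega=(x_\infty,v_\infty)$. To recognize points of $\Sc$ at a finite time, we use the sets
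\[
G_T=\big\{z:\ |y(T)|+|p(T)|+|\F^\flat(T,y(T))|\le T^{\beta/2},\quad I_T\le T^{-\beta/2},\quad I_1<\infty\big\}.
\]

\begin{lemma}\label{lem:GT}
For large $T$ we have $G_T\subset\Sc$, and $|\hat\Omega_T-\Omega|\lesssim T^{-\beta/2}$ on $G_T$.
\end{lemma}
\begin{proof}
Let $z\in G_T$. As long as the trajectory stays in the bulk after time $T$, \eqref{dphat} gives
\[
|\F^\flat(t,y(t))|\le T^{\beta/2}+1,\qquad|\hat p(t)-\hat p(T)|\le T^{-\beta/2},\qquad|y(t)-y(T)|\lesssim T^{\beta-1}.
\]
Hence $|y|+|p|\le CT^{\beta/2}\ell(t)<t^\beta$, and the trajectory cannot leave the bulk.
\end{proof}

\begin{proposition}\label{prop:wave}
Up to null sets, $\Omega:\Sc\to\R^6$ is a measure preserving bijection, and every characteristic issued from $\Sc$ scatters. Let $f_\infty=f_1\circ\Omega^{-1}$. Then $g(t)\to f_\infty$ in $L^1_{loc}$, and in $L^1$ if $\mu(\PP\setminus\Sc)=0$.
\end{proposition}

\begin{proof}
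\textbf{Step 1}: measure. Let $0\le\phi\in C_c(\R^6)$ have support $W$. By Fatou's lemma, $\int_\Sc\phi\circ\Omega\le\int\phi$. On the other hand, $|\F^\flat(T,v)|\le T^{\beta/4}$ for $(x,v)\in W$ outside a set of measure $O(T^{-\beta/4})$. Together with \eqref{IT}, this shows that $|\hat\Omega_T^{-1}(W)\setminus G_T|\to0$. By Lemma \ref{lem:GT},
\[
\int_\Sc\phi\circ\Omega\ge\int_{\hat\Omega_T^{-1}(W)\cap G_T}\phi\circ\hat\Omega_T-o(1)=\int\phi-o(1).
\]
So $\Omega$ maps Lebesgue measure on $\Sc$ to Lebesgue measure on $\R^6$. After removing a null set from $\Sc$, we may assume that $v_\infty$ is always a Lebesgue point of $\F_\infty$, different from the $\eta_j$.

On $\Sc$, \eqref{flat} gives $|\F^\flat(t,y(t))-\F^\flat(t,v_\infty)|\lesssim t^{\beta-1/4}$ for large $t$. Hence $\F^\flat(t,y(t))\to\F_\infty(v_\infty)$, and the error is $o(1/\ell)$ by \eqref{dphat}. Therefore $p=\F_\infty(v_\infty)\log t-x_\infty+o(1)$, which implies \eqref{scatter}.

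\textbf{Step 2}: injectivity. Let $z,z'\in\Sc$ have the same image. By Step 1, $U(t)=\sup_{\tau\ge t}|p(\tau)-p'(\tau)|$ tends to $0$, and $|y-y'|\le U/t$. For the continuous Sobolev function $\E(t)$, the classical inequality
\[
|\E(y)-\E(y')|\lesssim|y-y'|\big(\mathsf M(\nabla\E)(y)+\mathsf M(\nabla\E)(y')\big)
\]
holds at all points. For large $t$ both trajectories stay away from the $Y_j$, so
\[
U(t)\lesssim U(t)\int_t^\infty\big(\tau^{-2}+e(\tau,y(\tau))+e(\tau,y'(\tau))\big)\,d\tau .
\]
The integral tends to $0$. Thus $U=0$ for large $t$, and $z=z'$.

\textbf{Step 3}: convergence. Let $\Omega_t$ be given by \eqref{Omega}. It is defined almost everywhere and preserves measure. Since $V=y+p/t$, the bounds \eqref{L65} and \eqref{flat} give
\[
\int_{\{(y(t),p(t))\in\B_t\}}|\Omega_t-\hat\Omega_t|\,dz\lesssim\ell\,t^{\frac72\beta-\frac18}+t^{7\beta-1}\to0 .
\]
Hence $\Omega_t\to\Omega$ in measure on subsets of $\Sc$ of finite measure.

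Let $0\le h\in L^1\cap L^\infty$ vanish outside $\Sc$. Testing against $C_c(\R^6)$, we find that $h\circ\Omega_t^{-1}\to h\circ\Omega^{-1}$ weakly in $L^2$. All these functions have the same $L^2$ norm and the same $L^1$ norm. So the convergence is strong in $L^2$, and then in $L^1$. We apply this to $h=f_1\mathbf 1_\Sc$, and to $h=\mathbf 1_{\Omega^{-1}(W)}$ with $W$ compact. The second choice shows that the rest of $g(t)$ satisfies
\[
0\le(f_1\mathbf 1_{\PP\setminus\Sc})\circ\Omega_t^{-1}\le\|f_1\|_{L^\infty}\big(1-\mathbf 1_{\Omega^{-1}(W)}\circ\Omega_t^{-1}\big)\to0\quad\text{in }L^1(W).\qedhere
\]
\end{proof}

\subsection{A criterion for scattering}
Call a Borel set $\A\subset\PP$ \emph{regular} if $v_\infty$ is defined and bounded on $\A$, and if, for large $t$,
\[
\sup_\A|y(t)-v_\infty|\le r(t),\qquad\text{where }0<r(t)=o(t^{-1/2}).
\]
By \eqref{displ} and Egorov's theorem, regular sets exhaust $\mu$. For dyadic $Q$, let $\varrho_Q(t)$ be the image under $y(t)$ of the restriction of $\mu$ to $\A\cap\{Q/2<|p(t)|\le Q\}$. Put $\delta=\beta/20$.

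\begin{lemma}\label{lem:criterion}
If $\A$ is regular and
\[
\Sigma(t):=\sum_{t^\delta\le Q\le2t^{1/2}}Q^{-1}\big\||\cdot|^{-2}*\varrho_Q(t)\big\|_{L^\infty}\to0\qquad\text{as }t\to\infty,
\]
then $\mu(\A\setminus\Sc)=0$.
\end{lemma}
\begin{proof}
Let $\psi=\log\min\{\max\{|p|,t^\delta\},t^{1/2}\}-\delta\log t\ge0$. Along a characteristic, for almost every $t$,
\[
t\dot\psi\le\mathbf 1_{\{t^\delta<|p|<t^{1/2}\}}\frac{|\F(t,y)|}{|p|}+\frac{|p|^2}{t}.
\]
Now $|\F|\le|\cdot|^{-2}*(\sigma\varrho+\sum_jq_j\delta_{Y_j})$, and the measure in parentheses has constant mass. By Fubini's theorem and \eqref{pc},
\[
\int_\A\psi(T)\,d\mu\lesssim\int_1^T\Big(\frac{\Sigma(t)}t+\frac{\mathcal K(t)}{t^2}\Big)dt=o(\log T).
\]
Hence $\A_T=\A\cap\{|p(T)|\le T^{\beta/10}\}$ satisfies $\mu(\A\setminus\A_T)\to0$. On $\A_T$ the position $y(T)$ is bounded, so
\[
\int_{\A_T}|\F^\flat(T,y(T))|\,d\mu\lesssim T^{3\beta/10}.
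\]
Chebyshev's inequality and \eqref{IT} now give $\mu(\A\setminus G_T)\to0$, and we conclude with Lemma \ref{lem:GT}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:large}}
Since $g$ is bounded, it is enough to prove the convergence statements for $r=1$.

\begin{proof}[Proof of Parts (1) and (2)]
Write $\nu=\nu_{ac}+\nu_s$, where $\nu_s$ is carried by a Lebesgue null set $\mathcal N$. By Proposition \ref{prop:wave}, the image of $\mu|_\Sc$ under $v_\infty$ has density $\int f_\infty\,dx$. In particular, $\mu$-almost no point of $\Sc$ has $v_\infty\in\mathcal N$. Both parts will follow once we show that $\mu$-almost every $z$ with $v_\infty\notin\mathcal N$ lies in $\Sc$.

Such points are exhausted by regular sets $\A$ on which $v_\infty\notin\mathcal N$ and the density of $\nu_{ac}$ at $v_\infty$ is bounded. For such a set and large $t$, the density $\varrho_Q(t)$ has mass $O(s^3)$ in each ball of radius $s\ge r(t)$. Also $\varrho_Q\lesssim Q^3$. In $|\cdot|^{-2}*\varrho_Q$, distances larger than $r(t)$ therefore contribute $O(1)$. By \eqref{K2}, smaller distances contribute $O(r(t)Q^2)$. Thus
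\[
\Sigma(t)\lesssim t^{-\delta}+r(t)\,t^{1/2}\to0,
\]
and Lemma \ref{lem:criterion} applies.
\end{proof}

\begin{proof}[Proof of Part (3)]
It suffices to show that $\mu(\PP\setminus\Sc)=0$. Let the axis be $\R e_3$, and write $y=(y_\perp,y_3)$. By Proposition \ref{prop:unique} the solution is axisymmetric, and hence so is $\nu$. The angular momentum $(y\times p)\cdot e_3=(X\times V)\cdot e_3$ is conserved, and it is bounded on the support of $f_1$. Let $\dd(y,y')$ be the distance between the circles about the axis through $y$ and $y'$. If $\phi$ is the angle between $y_\perp$ and $y'_\perp$, then
\begin{equation}\label{dist}
|y-y'|^2=\dd(y,y')^2+4|y_\perp||y'_\perp|\sin^2(\phi/2).
\end{equation}

\textbf{Step 1}: the measure $\nu$. Since $\nu$ has finite energy, it gives no mass to lines or circles, which have zero capacity. Moreover, $\int|y-y_0|^{-1}d\nu(y)<\infty$ for $\nu$-almost every $y_0$. For such $y_0$, averaging over rotations with \eqref{dist} gives
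\begin{equation}\label{tube}
\nu\{\dd(\cdot,y_0)\le s\}\,\log(1/s)\lesssim\int_{\dd(y,y_0)\le s}\frac{d\nu(y)}{|y-y_0|}\to0\qquad\text{as }s\to0 .
\end{equation}
By Egorov's theorem, $\mu$ is exhausted by regular, rotation invariant sets $\A\subset\operatorname{supp}f_1$ with two further properties:
\begin{itemize}
\item for large $t$, the positions $y(t)$ lie in a fixed compact set disjoint from the axis;
\item the convergence \eqref{tube} is uniform over $y_0\in v_\infty(\A)$.
\end{itemize}
We fix such a set and verify the hypothesis of Lemma \ref{lem:criterion}.

\textbf{Step 2}: the sum $\Sigma(t)$. On $\A$, for large $t$, the azimuthal component of $p$ is bounded, by conservation of angular momentum. Therefore
\begin{equation}\label{slab}
\varrho_Q\lesssim Q^2 .
\end{equation}
Let $s=t^{-\delta/3}$. In $|\cdot|^{-2}*\varrho_Q$, distances larger than $s$ contribute $O(s^{-2})$. Their total contribution to $\Sigma(t)$ is $O(t^{-\delta/3})$.

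For smaller distances, fix a point $y_0$. We may assume that it lies within $s$ of the compact set above. Let $\mathsf m_Q(y_0)$ be the mass of $\varrho_Q$ in the tube $\{\dd(\cdot,y_0)\le s\}$. We average over rotations using \eqref{dist}, and then apply \eqref{slab}. For every $a>0$, this gives
\[
\int_{|y-y_0|\le s}\frac{\varrho_Q(y)}{|y-y_0|^2}\,dy\lesssim\int_{\dd(y,y_0)\le s}\frac{\varrho_Q(y)}{\dd(y,y_0)}\,dy\lesssim Q^2a+\frac{\mathsf m_Q(y_0)}a .
\]
Optimizing in $a$ bounds the left side by $CQ\,\mathsf m_Q(y_0)^{1/2}$.

Any two particles of $\A$ in this tube have asymptotic velocities at $\dd$-distance at most $2s+2r(t)\le4s$. By the uniformity in \eqref{tube},
\begin{equation}\label{mass}
\sup_{y_0}\sum_Q\mathsf m_Q(y_0)=o\big(1/\log(1/s)\big)=o(1/\log t).
\end{equation}
There are $O(\log t)$ values of $Q$ in the sum, so Cauchy--Schwarz and \eqref{mass} give $\sum_Q\mathsf m_Q(y_0)^{1/2}=o(1)$, uniformly in $y_0$. We have thus shown that
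\begin{equation}\label{Sigma'}
\Sigma'(t):=\Big\|\sum_{t^\delta\le Q\le2t^{1/2}}Q^{-1}\,|\cdot|^{-2}*\varrho_Q(t)\Big\|_{L^\infty}\to0 .
\end{equation}
In $\Sigma'$ the supremum is taken after the sum over $Q$. This is all that the proof of Lemma \ref{lem:criterion} uses, because Fubini's theorem there pairs the whole sum in \eqref{Sigma'} with the measure $\sigma\varrho+\sum_jq_j\delta_{Y_j}$. The lemma therefore holds with $\Sigma'$ in place of $\Sigma$, and $\mu(\A\setminus\Sc)=0$. Hence $\mu(\PP\setminus\Sc)=0$, and $\nu$ has the density $\int f_\infty\,dx$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BD} C.~Bardos and P.~Degond. Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 2:101--118, 1985.
\bibitem{Big} L.~Bigorgne. Homeomorphic modified wave operators for the Vlasov--Poisson system. arXiv:2606.06488.
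\bibitem{CM} S.~Caprino and C.~Marchioro. On the plasma-charge model. \emph{Kinet. Relat. Models}, 3:241--254, 2010.
\bibitem{CK} S.-H.~Choi and S.~Kwon. Modified scattering for the Vlasov--Poisson system. \emph{Nonlinearity}, 29:2755--2774, 2016.
\bibitem{CDL} G.~Crippa and C.~De Lellis. Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.}, 616:15--46, 2008.
\bibitem{DMS} L.~Desvillettes, E.~Miot, and C.~Saffirio. Polynomial propagation of moments and global existence for a Vlasov--Poisson system with a point charge. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 32:373--400, 2015.
\bibitem{FOPW} P.~Flynn, Z.~Ouyang, B.~Pausader, and K.~Widmayer. Scattering map for the Vlasov--Poisson system. arXiv:2101.01390.
\bibitem{Ho} E.~Horst. Symmetric plasmas and their decay. \emph{Comm. Math. Phys.}, 126:613--633, 1990.
\bibitem{IR} R.~Illner and G.~Rein. Time decay of the solutions of the Vlasov--Poisson system in the plasma physical case. \emph{Math. Methods Appl. Sci.}, 19:1409--1413, 1996.
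\bibitem{IPWW} A.~D.~Ionescu, B.~Pausader, X.~Wang, and K.~Widmayer. On the asymptotic behavior of solutions to the Vlasov--Poisson system. \emph{Int. Math. Res. Not.}, (12):8865--8889, 2022.
\bibitem{KW} B.~Kepka and K.~Widmayer. Modified scattering dynamics in the Vlasov--Poisson equation near an attractive point mass. arXiv:2511.04363.
\bibitem{LP} P.-L.~Lions and B.~Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system. \emph{Invent. Math.}, 105:415--430, 1991.
\bibitem{MMP} C.~Marchioro, E.~Miot, and M.~Pulvirenti. The Cauchy problem for the 3-D Vlasov--Poisson system with point charges. \emph{Arch. Ration. Mech. Anal.}, 201:1--26, 2011.
\bibitem{Mi} E.~Miot. A uniqueness criterion for unbounded solutions to the Vlasov--Poisson system. \emph{Comm. Math. Phys.}, 346:469--482, 2016.
\bibitem{Pan1} S.~Pankavich. Exact large time behavior of spherically symmetric plasmas. \emph{SIAM J. Math. Anal.}, 53:4474--4512, 2021.
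\bibitem{Pan2} S.~Pankavich. Asymptotic dynamics of dispersive, collisionless plasmas. arXiv:2106.06912.
\bibitem{PW} B.~Pausader and K.~Widmayer. Stability of a point charge for the Vlasov--Poisson system: the radial case. \emph{Comm. Math. Phys.}, 385:1741--1769, 2021.
\bibitem{PWY} B.~Pausader, K.~Widmayer, and J.~Yang. Stability of a point charge for the repulsive Vlasov--Poisson system. arXiv:2207.05644.
\bibitem{Per} B.~Perthame. Time decay, propagation of low moments and dispersive effects for kinetic equations. \emph{Comm. Partial Differential Equations}, 21:659--686, 1996.
\bibitem{Pf} K.~Pfaffelmoser. Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data. \emph{J. Differential Equations}, 95:281--303, 1992.
\bibitem{Rein} G.~Rein. The asymptotic behavior of solutions to the repulsive $n$-body problem. arXiv:1707.03626.
\bibitem{TY} Y.~Tsutsumi and K.~Yajima. The asymptotic behavior of nonlinear Schr\"odinger equations. \emph{Bull. Amer. Math. Soc.}, 11:186--188, 1984.
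\bibitem{W1} Z.~Wang. Propagation of energy moments for the plasma--charge model. arXiv:2610.06134.
\bibitem{W2} Z.~Wang. Uniform velocity support for the repulsive Vlasov--Poisson system. arXiv:2611.30914.
\end{thebibliography}

\end{document}
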